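# Simultaneous rational approximation on algebraic curves and gonality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a curve of genus $g$ over $\mathbf Q$, embedded in $\mathbf P^n$ by a complete linear system of large degree. We prove that its real points with exponent of simultaneous approximation at least $\lambda$ form a set of positive Hausdorff dimension exactly when $\lambda<1/(\gamma-1)$, where $\gamma$ is the gonality of $C$ over $\mathbf Q$. We express this dimension in terms of the gonality sequence, up to a factor $1+O((g+1/\lambda)/n)$. We also find the largest exponent of a transcendental point of $C$.

## 1. Introduction

The theorem of Jarník and Besicovitch gives the Hausdorff dimension of the set of points of $\mathbf R^n$ that are approximable by rational points with a prescribed exponent. For points confined to a curve, the answer depends on the arithmetic of the curve once the exponent is large. This paper identifies the arithmetic invariants involved when the curve is algebraic.

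Let $C$ be a smooth, projective, geometrically connected curve of genus $g$ over $\mathbf Q$, with $C(\mathbf R)\ne\emptyset$. Let $L$ be a line bundle on $C$, defined over $\mathbf Q$, of degree $d\ge 2g+1$. A rational basis of $H^0(L)$ embeds $C$ in $\mathbf P^n$, where $n=d-g$. For $p\in C(\mathbf C)$, let $\hat p\in\mathbf C^{n+1}$ be a unit vector representing $p$, chosen real when $p$ is real.

**Definition 1.1.** For $\xi\in C(\mathbf R)$, the exponent $\lambda_L(\xi)$ is the supremum of the $\lambda$ for which
$$\|x\wedge\hat\xi\|\le\|x\|^{-\lambda}\tag{1.1}$$
has infinitely many non-zero solutions $x\in\mathbf Z^{n+1}$. We put
$$W_L(\lambda)=\{\xi\in C(\mathbf R):\lambda_L(\xi)\ge\lambda\}.$$

If $\xi=(1:\xi_1:\dots:\xi_n)$, this is the usual exponent of simultaneous approximation to $\xi_1,\dots,\xi_n$. It does not depend on the basis. It is always at least $1/n$, with equality almost everywhere by a theorem of Kleinbock and Margulis [18].

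The first question below is the case of algebraic curves of Problem 2.1 of Beresnevich and Yang [6].

**Problem 1.2.** What is the Hausdorff dimension of $W_L(\lambda)$? For which $\lambda$ is it positive? How large can $\lambda_L$ be at a transcendental point?

Near $1/n$ the answer does not depend on the curve. Beresnevich [4] obtained the following bound.

**Theorem B.** *If $n\ge2$ and $1/n\le\lambda<3/(2n-1)$, then*
$$\dim W_L(\lambda)\ge\frac{n+1}{1+\lambda}-(n-1).$$

Equality is known for $n=2$ [5, 22], and for all $n$ when $\lambda$ is close enough to $1/n$ [6, 19].

At the other end, suppose that $C$ is cut out by forms of degree $e$ and that $\lambda>e-1$. Then the large solutions of (1.1) lie on $C$ itself; see for instance [8, 13]. For $d\ge2g+2$, this reduces the range $\lambda>1$ to the study of $C(\mathbf Q)$.

Between these ranges, precise results have concerned the Veronese curve, that is, $C=\mathbf P^1$ and $L=\mathcal O(n)$. Schleischitz [20] treated $\lambda>1$, and Badziahin and Shulga [3] recently completed the case $n=3$. For general $n$, Badziahin and Bugeaud [2] proved the following.

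**Theorem BB.** *For the Veronese curve, $\lambda\ge1/n$ and $1\le j\le n$, we have*
$$\dim W_L(\lambda)\ge\frac{(j+1)(1-(j-1)\lambda)}{(n-j+1)(1+\lambda)}.$$
*If $\lambda>2/n$, an upper bound is obtained by replacing $n-j+1$ with $n-2j+2$ and maximizing over $j\le1+1/\lambda$.*

For curves of positive genus and $3/(2n-1)<\lambda\le1$, we know of no earlier estimate that takes the arithmetic of $C$ into account. We answer the last two questions of Problem 1.2 for every curve, under an explicit lower bound on $d$, and we answer the first one asymptotically. We do not obtain the exact value of a positive dimension for fixed $n$.

Throughout, $\|\cdot\|$ is a Euclidean or Hermitian norm, $t_+=\max\{t,0\}$, and $1/0=+\infty$. We use the metric $\operatorname{dist}(p,q)=\|\hat p\wedge\hat q\|$, which is at most $1$. A *rational divisor* is a divisor defined over $\mathbf Q$. A *prime divisor* is the sum of the conjugates of an algebraic point. Implied constants may depend on $C$, $L$ and the parameters held fixed, but never on the approximating vector, section or divisor.

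## 2. Main results

For $j\ge1$, let $\gamma_j$ be the least degree of a rational divisor $D$ with $h^0(D)\ge j+1$. We have $\gamma_j\ge j$. The integer $\gamma=\gamma_1$ is the gonality of $C$ over $\mathbf Q$, that is, the least degree of a non-constant morphism $C\to\mathbf P^1$ defined over $\mathbf Q$.

**Theorem 2.1.** *Assume that $d\ge2g+2\gamma$, and let $\lambda>0$. Then $\dim W_L(\lambda)>0$ if and only if $\lambda<1/(\gamma-1)$.*

The largest exponent is governed by another invariant. Let $\delta$ be the least integer such that $C(\mathbf R)$ contains infinitely many algebraic points of degree at most $\delta$. This is a real version of the invariant studied by Smith and Vogt [21], and $\delta\le\gamma$.

**Theorem 2.2.** *Assume that $d\ge2g+2\delta$. Apart from the finitely many real algebraic points of degree less than $\delta$, every $\xi\in C(\mathbf R)$ satisfies*
$$\lambda_L(\xi)\le\frac1{\delta-1}.$$
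*Equality holds for uncountably many $\xi$.*

The value of the dimension involves the whole sequence $(\gamma_j)$. Set
$$\Phi_C(\lambda)=\max_{j\ge1}\frac{(j+1)\bigl(1-(\gamma_j-1)\lambda\bigr)_+}{1+\lambda}.$$
This is a continuous function of $\lambda>0$ that does not depend on $L$.

**Theorem 2.3.** *Let $\lambda>0$ and $k=\lfloor1/\lambda\rfloor$. If $n\ge2g+3k+3$, then*
$$\frac{\Phi_C(\lambda)}{n}\le\dim W_L(\lambda)\le\frac{\Phi_C(\lambda)}{n-2g-3k}.$$

Thus $n\dim W_L(\lambda)$ tends to $\Phi_C(\lambda)$ as $d\to\infty$. The two bounds remain asymptotically equal when $\lambda$ decreases with $n$, provided that $n\lambda\to\infty$.

For an elliptic curve, $\gamma_j=j+1$, so $\Phi_C(\lambda)=2(1-\lambda)/(1+\lambda)$ on $[1/4,1]$. The largest exponent of a transcendental point is $1$ if the rank is zero, and $+\infty$ otherwise.

The two thresholds can also be finite and distinct. Let $C$ have genus at least $5$ and be a double cover, over $\mathbf Q$, of an elliptic curve with infinitely many rational points in the image of $C(\mathbf R)$. Then $\delta=2$, while $\gamma=4$ by the Castelnuovo–Severi inequality. For $d\ge2g+8$ and $1/3\le\lambda\le1$, the set $W_L(\lambda)$ is therefore uncountable and of dimension zero.

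The next special case applies in particular to the Fermat curves.

**Corollary 2.4.** *Let $C$ be a smooth projective plane curve over $\mathbf Q$ of degree $e\ge3$ with a rational point, and let $t\ge e-1$ be an integer. Consider the real affine points $(\xi,\eta)$ of $C$ for which*
$$\max_{i+j\le t}\ \min_{a\in\mathbf Z}|q\xi^i\eta^j-a|<q^{-\lambda}$$
*holds for infinitely many positive integers $q$. They form a set of positive dimension if and only if $\lambda<1/(e-2)$.*

Indeed, these monomials span $H^0(\mathcal O_C(t))$, and $\gamma=e-1$ by Noether's theorem. Hence $2g+2\gamma=e(e-1)\le et$, and Theorem 2.1 applies.

Section 3 contains the lower bounds. In Section 4 we show that good approximations come from algebraic points of small degree and controlled height, and we prove Theorems 2.1 and 2.3. Theorem 2.2 is proved in Section 5.

## 3. Lower bounds

We identify $\mathbf C^{n+1}$ with the dual of $H^0(L)\otimes\mathbf C$. For any other line bundle over $\mathbf Q$, we fix a continuous metric $|\cdot|$ and a rational basis of sections. The basis defines a norm and a lattice of integral sections.

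The next proposition extends to all curves the argument with Minkowski's theorem in [2, Theorem 3.1].

**Proposition 3.1.** *Let $M$ be a line bundle over $\mathbf Q$ of degree $m$, where $1\le m\le\min\{n,d-2g+1\}$. Put $a=n+1-m$ and let $w>a$. Let $\xi\in C(\mathbf R)$, and suppose that $|s(\xi)|\ll\|s\|^{1-w}$ for infinitely many integral sections $s$ of $M$. Then*
$$\lambda_L(\xi)\ge\frac{w-a}{(m-1)w+a}.$$

*Proof.* We may assume that $\xi$ is not rational, since otherwise $\lambda_L(\xi)=+\infty$. By Riemann–Roch, $H^0(L\otimes M^{-1})$ has dimension $a$. Choose a basis $t_1,\dots,t_a$ such that each $st_i$ is integral whenever $s$ is.

Let $s$ be as in the statement, with $S=\|s\|$ large. The annihilator $V\subset\mathbf R^{n+1}$ of $st_1,\dots,st_a$ has dimension $m$. The covolume of $V\cap\mathbf Z^{n+1}$ is at most $\|st_1\wedge\dots\wedge st_a\|\ll S^a$.

A product of non-zero sections is non-zero, so $\|st\|\gg\|s\|\|t\|$ by compactness. The distance from $\hat\xi$ to $V$ is therefore
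$$\max_{t\ne0}\frac{|\hat\xi(st)|}{\|st\|}\ll\frac{|s(\xi)|}{S}\ll S^{-w}.$$
Choose a unit vector $v\in V$ with $\|v-\hat\xi\|\ll S^{-w}$.

The cylinder in $V$ with axis $\mathbf Rv$, half-length $X$ and radius $XS^{-w}$ has volume $\asymp X^mS^{-(m-1)w}$. By Minkowski's theorem, it contains a non-zero integer point $x$ for some $X\asymp S^{(a+(m-1)w)/m}$. Then
$$\|x\|\ll S^{(a+(m-1)w)/m},\qquad\|x\wedge\hat\xi\|\ll S^{-(w-a)/m}.$$
Since $x\wedge\hat\xi$ is non-zero and tends to zero, infinitely many $x$ arise. The result follows. ∎

**Corollary 3.2.** *If $\lambda\ge1/n$, $(\gamma_j-1)\lambda<1$ and $\gamma_j\le d-2g+1$, then*
$$\dim W_L(\lambda)\ge\frac{(j+1)(1-(\gamma_j-1)\lambda)}{(n+1-\gamma_j)(1+\lambda)}.$$

*Proof.* Put $m=\gamma_j$, so that $j\le m\le n$, and
$$w=\frac{(n+1-m)(1+\lambda)}{1-(m-1)\lambda}.$$
Since $\lambda\ge1/n$, we have $w\ge n+1\ge j+1$.

Take $M$ of degree $m$ with independent integral sections $s_0,\dots,s_j$. The map $(s_1/s_0,\dots,s_j/s_0)$ embeds a suitable arc of $C(\mathbf R)$ as an analytic curve in $\mathbf R^j$ that lies in no affine hyperplane. Such a curve is extremal [18].

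Dickinson and Dodson [12] proved the following for an extremal $C^1$ curve in $\mathbf R^j$ and $v\ge j$. The points $y$ of the curve for which $|q_0+q\cdot y|<\|q\|^{-v}$ has infinitely many integer solutions form a set of dimension at least $(j+1)/(v+1)$. For $j=1$ this is the Jarník–Besicovitch theorem.

We take $v=w-1$. By Proposition 3.1, the corresponding points of $C(\mathbf R)$ lie in $W_L(\lambda)$. ∎

## 4. Upper bounds

On the Veronese curve, Davenport and Schmidt [11] and Badziahin and Bugeaud [2] use Hankel determinants to attach a polynomial of small height to a good approximation. For a general curve, we use the equations of its secant varieties in place of these determinants.

For an effective divisor $D$ over $\mathbf C$, let $\langle D\rangle\subset\mathbf C^{n+1}$ be the annihilator of $H^0(L(-D))$. If $\deg D\le d-2g+1$, this space has dimension $\deg D$ and varies algebraically with $D$. The sum $\langle D\rangle+\langle D'\rangle$ equals $\langle\operatorname{lcm}(D,D')\rangle$, so a count of dimensions gives
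$$\langle D\rangle\cap\langle D'\rangle=\langle\gcd(D,D')\rangle\qquad\text{if }\deg D+\deg D'\le d-2g+1.\tag{4.1}$$

Let $\Sigma_m$ be the union of the spaces $\langle D\rangle$ with $\deg D=m$, and put $\Sigma_0=\{0\}$. For $1\le m\le d-2g+1$, this is the cone over the variety of $m$-secant $(m-1)$-planes, and it is defined over $\mathbf Q$. We need the following case of a theorem of Ein, Niu and Park [14, Theorem 1.2].

**Theorem ENP.** *If $m\ge1$ and $d\ge2g+2m$, then the ideal of $\Sigma_m$ is generated by forms of degree $m+1$.*

Fix an integer $r\ge1$ with $d\ge2g+2r$. For $D=p_1+\dots+p_m$, write
$$\operatorname{dist}(\xi,D)=\prod_{i=1}^m\operatorname{dist}(\xi,p_i).$$

**Lemma 4.1.** *If $\deg D\le r$, then the distance from $\hat\xi$ to $\langle D\rangle$ is $\asymp\operatorname{dist}(\xi,D)$.*

*Proof.* We first show that, for $m\le r+1$,
$$\|\hat p_1\wedge\dots\wedge\hat p_m\|\asymp\prod_{i<j}\operatorname{dist}(p_i,p_j).\tag{4.2}$$
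By compactness, it suffices to work near a given point of $C^m$. Group together its coordinates that coincide. For each group, choose a local parameter $z$ and a holomorphic lift $v(z)$ of the embedding.

Within each group, replace the vectors $v(z_i)$ by their successive divided differences. This divides the exterior product by the Vandermonde determinant of the group. The new vectors are holomorphic in the $z_i$, and they form a basis of $\langle p_1+\dots+p_m\rangle$ even when points coincide. Their exterior product is thus locally bounded and bounded away from zero, which gives (4.2).

For reduced $D$, the distance in the lemma equals
$$\|\hat\xi\wedge\hat p_1\wedge\dots\wedge\hat p_m\|\,/\,\|\hat p_1\wedge\dots\wedge\hat p_m\|,$$
and (4.2) applies. The general case follows by continuity. ∎

For $1\le m\le r+1$, let $I_m$ be the space of forms of degree $m$ that vanish on $\Sigma_{m-1}$. It has a basis with integer coefficients. Its set of common zeros is $\Sigma_{m-1}$, trivially for $m=1$ and by Theorem ENP otherwise.

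Let $G\in I_m$ with $m\ge2$, and let $\widetilde G$ be the associated symmetric multilinear form. If $v_1,\dots,v_{m-1}$ lie in $\Sigma_1$, then $G(\sum t_iv_i)$ vanishes identically. Its coefficient of $t_1^2t_2\cdots t_{m-1}$ gives $\widetilde G(v_1,v_1,v_2,\dots,v_{m-1})=0$. Since $\Sigma_1$ spans $\mathbf C^{n+1}$, we get
$$\widetilde G(v,v,\cdot,\dots,\cdot)=0\qquad(v\in\Sigma_1).\tag{4.3}$$

**Lemma 4.2.** *Fix $G\in I_m$ and $\lambda>0$. Every solution $x$ of (1.1) satisfies*
$$|G(x)|\ll\|x\|^{1-(m-1)\lambda}.$$

*Proof.* This is clear for $m=1$. Otherwise, write $x=t\hat\xi+y$ with $|t|\le\|x\|$ and $\|y\|\le\|x\|^{-\lambda}$. By (4.3), we have $G(x)=mt\,\widetilde G(\hat\xi,y,\dots,y)+G(y)$. ∎

Next we show that the values of these forms at a point of $\langle D\rangle$ depend, up to a common factor, only on $D$. Let $\Delta=\sum_{i<j}\{p_i=p_j\}$, a divisor on $C^m$. The link between secant varieties and the line bundle below is known from the work of Bertram [7] and from [9, 14]. We prove the statement that we need.

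**Lemma 4.3.** *Let $m\le r$, and let $G_0,\dots,G_N$ be a basis of $I_m$ with integer coefficients. There is a morphism $\psi:C^m\to\mathbf P^N$ over $\mathbf Q$ such that $\psi^*\mathcal O(1)\cong L^{\boxtimes m}(-2\Delta)$ and*
$$\psi(p_1,\dots,p_m)=(G_0(x):\dots:G_N(x))\tag{4.4}$$
*for every $x\in\langle p_1+\dots+p_m\rangle\setminus\Sigma_{m-1}$.*

*Proof.* The spaces $\langle D\rangle$, with $D=p_1+\dots+p_m$, form a vector bundle over $C^m$. Let $U$ be the open subset of its total space where $x\notin\Sigma_{m-1}$. By (4.1), $\langle D\rangle\cap\Sigma_{m-1}$ is the union of the finitely many proper subspaces $\langle D'\rangle$ with $D'<D$. Hence $U$ meets every fibre. The right-hand side of (4.4) defines a morphism on $U$.

Suppose that the $p_i$ are distinct and represented by vectors $v_i$. By (4.3),
$$G(t_1v_1+\dots+t_mv_m)=m!\,t_1\cdots t_m\,\widetilde G(v_1,\dots,v_m)\qquad(G\in I_m).\tag{4.5}$$
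So the morphism is constant on the fibres of $U$ outside $\Delta$. By density in the irreducible variety $U\times_{C^m}U$, it is constant on all fibres. Since $U\to C^m$ has local sections, it descends to a morphism $\psi$.

Outside $\Delta$, formula (4.5) shows that $\psi$ is given by the sections $\widetilde G_i(v_1,\dots,v_m)$ of $L^{\boxtimes m}$. These are defined over $\mathbf Q$ and have no common zero there.

Now work near a point of $\Delta$ with a single coincidence, say $p_1=p_2$. With local lifts as in Lemma 4.1, the vector
$$x=\frac{v(z_2)-v(z_1)}{z_2-z_1}+v_3+\dots+v_m$$
is a holomorphic section of $U$, including along $z_1=z_2$. By (4.5),
$$m!\,\widetilde G_i(v_1,\dots,v_m)=-(z_2-z_1)^2\,G_i(x),$$
and the functions $G_i(x)$ have no common zero.

Therefore $\psi^*\mathcal O(1)\cong L^{\boxtimes m}(-2\Delta)$ outside a set of codimension two. As $C^m$ is smooth, the isomorphism holds everywhere. ∎

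We now introduce heights, referring to [17, Part B] for their standard properties. Fix a morphism $f:C\to\mathbf P^1$ of degree $\gamma$ over $\mathbf Q$. For algebraic points $p_i$, put
$$H(p_1+\dots+p_m)=\prod_{i=1}^mH(f(p_i))^{1/\gamma},$$
with the absolute Weil height on the right. Then $H(D)\ge1$ and $H(D+D')=H(D)H(D')$. Only finitely many effective rational divisors have bounded degree and height.

Let $F$ be the numerical class of $\sum_i\{p_i=p_0\}$ on $C^m$, where $p_0$ is any point. This class is ample, and $\log H$ is a Weil height for a $\mathbf Q$-divisor in it. The class $(g+m-1)F-\Delta$ is the pull-back of the theta class of the Jacobian [1, Chapter VIII, §5], so it is nef.

The sum of a nef class and an ample class is ample, and ample heights are bounded below. Hence, for any divisor $E$ on $C^m$, any integer $a$ and any $\varepsilon>0$,
$$E-aF\ \text{nef}\quad\Longrightarrow\quad h_E\ge(a-\varepsilon)\log H-O(1).\tag{4.6}$$

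For $m\le r$, put $b_m=d-2(g+m-1)$. Note that $b_m\ge2$.

**Proposition 4.4.** *Let $\lambda>1/r$, and let $x$ be a solution of (1.1) with $X=\|x\|$ sufficiently large. There is an effective rational divisor $D$ of degree $m$, with $1\le m\le r$, such that for every $\varepsilon>0$*
$$\operatorname{dist}(\xi,D)\ll X^{-1-\lambda},\qquad H(D)^{b_m-\varepsilon}\ll X^{1-(m-1)\lambda}.\tag{4.7}$$

*Proof.* Take a basis of $I_{r+1}$ with integer coefficients. By Lemma 4.2, its values at $x$ are integers of size $\ll X^{1-r\lambda}$. They vanish for large $X$, so $x\in\Sigma_r$.

Let $m$ be minimal with $x\in\Sigma_m$, and choose $D$ of degree $m$ with $x\in\langle D\rangle$. By (4.1), $D$ is unique. It is therefore fixed by every automorphism of $\mathbf C$, so it is rational.

The distance from $\hat\xi$ to $\mathbf Rx$ is at most $X^{-1-\lambda}$. Lemma 4.1 then gives the first estimate.

By Lemmas 4.2 and 4.3, the point $\psi(p_1,\dots,p_m)$ has integer coordinates of size $\ll X^{1-(m-1)\lambda}$, not all zero. On the other hand, the class of $\psi^*\mathcal O(1)$ is
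$$dF-2\Delta=b_mF+2\bigl((g+m-1)F-\Delta\bigr).$$
By (4.6), the height of this point is $\gg H(D)^{b_m-\varepsilon}$. This gives the second estimate. ∎

When $m\le r$ and $(m-1)\lambda<1$, set
$$w_m(\lambda)=\frac{b_m(1+\lambda)}{1-(m-1)\lambda},\qquad\kappa_m(\lambda)=\max\Bigl\{\frac{w_m(\lambda)}m,\ w_m(\lambda)-(g+m-1)\Bigr\}>0.$$

**Proposition 4.5.** *Suppose that $\xi\in C(\mathbf R)$ is not algebraic of degree at most $r$, and that $\lambda_L(\xi)>\lambda>1/r$. Then there is an $m\le r$, with $(m-1)\lambda<1$, that has the following property. For every $\kappa<\kappa_m(\lambda)$, infinitely many prime divisors $P$ of degree at most $m$ contain a point $p$ with*
$$\operatorname{dist}(\xi,p)\le H(P)^{-\kappa}.\tag{4.8}$$

*Proof.* Take an infinite sequence of solutions of (1.1) whose divisors $D$ have the same degree $m$. The numbers $\operatorname{dist}(\xi,D)$ are positive and tend to zero, so $H(D)\to\infty$. Then (4.7) forces $(m-1)\lambda<1$. For every $w'<w_m(\lambda)$, it also gives $\operatorname{dist}(\xi,D)\le H(D)^{-w'}$ far enough along the sequence.

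Let $0<w<w'$. We claim that
$$\operatorname{dist}(\xi,P)\le H(P)^{-w}\tag{4.9}$$
for infinitely many prime divisors $P$ of degree at most $m$. Otherwise $\operatorname{dist}(\xi,P)\gg H(P)^{-w}$ for all such $P$. Multiplying over the components of $D$ would give $\operatorname{dist}(\xi,D)\gg H(D)^{-w}$, a contradiction.

Let $P=p_1+\dots+p_e$ satisfy (4.9), where $p_1$ is nearest to $\xi$. Since $e\le m$, we have $\operatorname{dist}(\xi,p_1)\le H(P)^{-w/m}$.

For the other bound, note that $-\sum_{i<j}\log\operatorname{dist}(p_i,p_j)$ is an archimedean local height for $\Delta$ on $C^e$. It takes the same value at all conjugates of $(p_1,\dots,p_e)$, because conjugation permutes the coordinates. The non-archimedean contribution to $h_\Delta$ is bounded below, so this value is at most $h_\Delta+O(1)$. Applying (4.6) to $E=-\Delta$, we get
$$\prod_{i<j}\operatorname{dist}(p_i,p_j)\gg H(P)^{-(g+m-1)-\varepsilon}.$$
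All distances are at most $1$, and $\operatorname{dist}(p_1,p_j)\le2\operatorname{dist}(\xi,p_j)$. Hence (4.9) yields
$$\operatorname{dist}(\xi,p_1)\ll H(P)^{-w+g+m-1+\varepsilon}.$$
It remains to take $w$ close to $w_m(\lambda)$ and $\varepsilon$ small. ∎

Finally we count divisors. Let $\ell(m)$ be the largest value of $h^0(D)$ over the rational divisors $D$ of degree at most $m$.

**Lemma 4.6.** *For $T\ge2$, the number of effective rational divisors of degree at most $m$ and height at most $T$ is $\ll T^{\ell(m)+\varepsilon}$. If $m<\gamma$, it is $\ll T^\varepsilon$.*

*Proof.* It suffices to treat divisors of degree exactly $m$. Fix one of them, $D_0$, and let $J$ be the Jacobian of $C$. The Néron–Tate height of $[D-D_0]\in J(\mathbf Q)$ is $\ll1+\log H(D)$. By the Mordell–Weil theorem, our divisors lie in $\ll T^\varepsilon$ linear equivalence classes. If $m<\gamma$, each class contains only one effective divisor, and we are done.

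In general, we show that each class contributes $\ll T^{\ell(m)}$ divisors, uniformly in the class. Fix a line bundle $A$ over $\mathbf Q$ of degree at least $m+g$. The norm along $f$ of a non-zero section $u$ of $A$ is a non-zero binary form with divisor $f_*(\operatorname{div}u)$. Its coefficients are forms of degree $\gamma$ in $u$, without common non-trivial complex zero. Its height is therefore $\asymp H(u)^\gamma$, and also $\asymp H(\operatorname{div}u)^\gamma$. Hence
$$H(\operatorname{div}u)\asymp\|u\|\qquad\text{for primitive integral }u.$$

Given a class, Riemann–Roch provides an effective rational divisor $E$ such that $A(-E)$ represents it. The integral sections of $A$ that vanish on $E$ form a lattice of rank at most $\ell(m)$. Up to sign, its primitive vectors correspond to the effective rational divisors $D$ of the class, through $\operatorname{div}u=D+E$.

These vectors satisfy $\|u\|\asymp H(D)H(E)$. So every non-zero vector of the lattice has norm $\gg H(E)$, while those to be counted have norm $\ll TH(E)$. A packing argument bounds their number by $O(T^{\ell(m)})$. ∎

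Algebraic points do not affect the dimension. We cover the other points by the balls (4.8), and apply Lemma 4.6 and the Hausdorff–Cantelli lemma. For $d\ge2g+2r$ and $\lambda>1/r$, we obtain
$$\dim\{\xi:\lambda_L(\xi)>\lambda\}\le\max_{\substack{\gamma\le m\le r\\(m-1)\lambda<1}}\frac{\ell(m)}{\kappa_m(\lambda)},\tag{4.10}$$
where an empty maximum is $0$.

*Proof of Theorem 2.1.* Suppose that $(\gamma-1)\lambda<1$. Since $n\ge\gamma$, we may increase $\lambda$ so that $\lambda\ge1/n$ also holds. Corollary 3.2 with $j=1$ then gives $\dim W_L(\lambda)>0$.

Suppose now that $\gamma\ge2$ and $\lambda\ge1/(\gamma-1)$. Apply (4.10) with $r=\gamma$ and an exponent $\lambda'$ in $(1/\gamma,1/(\gamma-1))$. This gives
$$\dim W_L(\lambda)\le\gamma\,\ell(\gamma)/w_\gamma(\lambda'),$$
which tends to zero as $\lambda'\to1/(\gamma-1)$. ∎

*Proof of Theorem 2.3.* Put $r=k+1$. Then $\lambda>1/r\ge1/n$ and $d\ge3g+3r$. Every $j$ with $(\gamma_j-1)\lambda<1$ satisfies $\gamma_j\le r$, so the lower bound follows from Corollary 3.2.

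For the upper bound, let $1/r<\lambda'<\lambda$, and let $m$ occur in (4.10) for $\lambda'$. Since $(1+\lambda')/(1-(m-1)\lambda')\ge1$, we have
$$\kappa_m(\lambda')\ge\frac{(d-3(g+m-1))(1+\lambda')}{1-(m-1)\lambda'}\ge\frac{(n-2g-3k)(1+\lambda')}{1-(m-1)\lambda'}.$$
Write $\ell(m)=j+1$. Then $j\ge1$ and $\gamma_j\le m$, whence
$$\frac{\ell(m)}{\kappa_m(\lambda')}\le\frac{\Phi_C(\lambda')}{n-2g-3k}.$$
We conclude by letting $\lambda'$ tend to $\lambda$. ∎

## 5. The largest exponent and a further result

We use two theorems of Faltings, from [15] and [16] respectively.

**Theorem F.** *Let $Z$ be a closed subvariety of an abelian variety $J$ over a number field $K\subset\mathbf C$, and let $H_J$ be an ample multiplicative height.*

(i) *For every $\varepsilon>0$, only finitely many $y\in J(K)\setminus Z$ lie within distance $H_J(y)^{-\varepsilon}$ of $Z(\mathbf C)$.*

(ii) *For every subgroup $\Gamma$ of $J(K)$, the set $Z\cap\Gamma$ is a finite union of cosets of subgroups of $\Gamma$.*

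*Proof of the inequality in Theorem 2.2.* We may assume that $\delta\ge2$. Suppose that $\lambda_L(\xi)>1/(\delta-1)$ and that $\xi$ is not algebraic of degree less than $\delta$. Proposition 4.5 with $r=\delta-1$ gives some $\kappa>0$ and infinitely many solutions of (4.8) of the same degree $e<\delta$.

By the definition of $\delta$, all but finitely many of the points $p$ are non-real. For these, $P$ also contains $\bar p\ne p$, and
$$\operatorname{dist}(p,\bar p)\le2H(P)^{-\kappa}.$$

Choose a number field $K$ and a point $p_0\in C(K)$. Let $u:C^e\to J$ send $(p_i)$ to the class of $\sum(p_i-p_0)$, and put $Z=u(\Delta)$. Since $e<\gamma$, the reduced divisor $P$ is the only effective divisor in its class. Hence the points $u(P)\in J(K)$ are distinct and lie outside $Z$.

As $u$ is Lipschitz, the distance from $u(P)$ to $Z$ is $\ll H(P)^{-\kappa}$. Moreover, $H_J(u(P))\ll H(P)^c$ for some constant $c$. This contradicts Theorem F(i). ∎

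*Proof of the last assertion of Theorem 2.2.* Let $S$ be the set of real algebraic points of degree at most $\delta$. A point of degree $m$ is represented by a vector in a rational subspace of dimension at most $m$. Dirichlet's theorem in that subspace gives $S\subset W_L(1/(\delta-1))$.

The set $W_L(1/(\delta-1))$ is a countable intersection of open sets. By Baire's theorem, it is uncountable as soon as $S$ has a non-empty subset $S'$ without isolated points. If $\delta=\gamma$, we take for $S'$ the real points of $f^{-1}(\mathbf P^1(\mathbf Q))$, which are dense in $C(\mathbf R)$.

Assume that $\delta<\gamma$, and fix a rational divisor $D_0$ of degree $\delta$. Let $\Gamma\subset J(\mathbf Q)$ be the group of classes of rational divisors of degree zero. Let $Z$ be the image of $\operatorname{Sym}^\delta C$ under $D\mapsto[D-D_0]$. This map identifies the effective rational divisors of degree $\delta$ with $Z\cap\Gamma$.

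By Theorem F(ii), $Z\cap\Gamma$ is a finite union of cosets. Let $S'$ be the set of real points of degree exactly $\delta$ whose prime divisor lies in one of the infinite cosets. It contains all but finitely many points of $S$, so it is non-empty.

Let $p\in S'$ have prime divisor $P$. An infinite subgroup of the compact group $J(\mathbf C)$ has no isolated points. So the class of $P$ is a limit of classes of divisors $D_i\ne P$ in the same coset. Since $\operatorname{Sym}^\delta C$ is compact and $P$ is alone in its class, $D_i\to P$.

As $P$ is reduced, $D_i$ has exactly one point $p_i$ near $p$ when $i$ is large. This point is real, because $D_i$ is invariant under complex conjugation. It differs from $p$, since otherwise $D_i$ would contain $P$ and hence equal it. Only finitely many real points have degree less than $\delta$, so $p_i\in S'$ for large $i$. Thus $p$ is not isolated in $S'$. ∎

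We end with algebraic curves on which every exponent has the order of magnitude given by Dirichlet's theorem.

**Corollary 5.1.** *For every even $n\ge4$, there is a curve of genus one over $\mathbf Q$ that spans $\mathbf P^n$, has real points, and satisfies $\lambda_L(\xi)\le2/(n-2)$ at every real point $\xi$.*

*Proof.* By a theorem of Clark [10], there is a curve of genus one over $\mathbf Q$ on which the least positive degree of a rational divisor is $n+1$. This degree is odd, so the curve has real points. Take $L$ of degree $n+1$ and $r=(n-2)/2$. There is no effective rational divisor of degree between $1$ and $r$, so Proposition 4.4 gives $\lambda_L(\xi)\le1/r$. ∎

By Theorem B, the bound $2/(n-2)$ cannot be lowered below $3/(2n-1)$. These curves have $\gamma=n+1$, so Theorem B also shows that Theorem 2.1 requires some lower bound on $d$ in terms of the gonality.
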